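\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\bB}{\mathbb{B}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fm}{\mathfrak{m}}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\re}{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
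\newtheorem{example}{Example}

\begin{document}

\title[Invariant subspaces of commuting row contractions]{Invariant subspaces of commuting row contractions with trace class defect}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{47A15, 47A13, 47A45 (46E22, 46J20)}

\begin{abstract}
Compressions of the $d$-shift to co-invariant subspaces of the Drury--Arveson space are the multivariate counterparts of the Jordan blocks of Sz.-Nagy and Foias. We prove that every such compression has a non-trivial invariant subspace, provided that it acts on a space of dimension at least two. Equivalently, the maximal weak-$*$ closed ideals of the multiplier algebra are the kernels of the point evaluations. More generally, we obtain invariant subspaces for all commuting row contractions $T$ such that $I-\sum T_kT_k^*$ is of trace class, and hyperinvariant subspaces when $T$ is also pure and not scalar. No assumption is made on the spectrum. The factorization of inner functions is replaced by potential theory on the sphere. We also show that rigidity of invariant subspaces can fail for annihilating ideals with a single common zero, which answers a question of Clou\^atre and Timko.
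\end{abstract}
\maketitle

\section{Introduction}

The Jordan model theory for contractions of class $C_0$ is built from the compressions of the unilateral shift to the spaces $H^2\ominus\theta H^2$, where $\theta$ is an inner function \cite{bercovici},\cite{nagy}. The invariant subspaces of such a compression correspond to the inner divisors of $\theta$. In particular, there are non-trivial ones as soon as the space has dimension at least two: one divides out a zero of $\theta$ if there is one, and takes a square root of $\theta$ otherwise.

For commuting row contractions, the role of the Hardy space is played by the Drury--Arveson space $H^2_d$ on the unit ball $\bB_d$ \cite{arveson1998}. Inner functions give way to weak-$*$ closed ideals $\J$ of the multiplier algebra $\M_d$, and the model operators are the compressions $M_\J$ of the $d$-shift to the spaces $H_\J=H^2_d\ominus\ol{\J}$. Clou\^atre and Timko \cite{CT} set out to extend the Jordan model theory to this setting (see also \cite{CT2}). They proved that each cyclic pure commuting row contraction has some $M_\J$ as a quasi-affine transform, and they studied the extent to which invariant subspaces are determined by their annihilators.

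A more basic question underlies this program: does $M_\J$ have any non-trivial invariant subspaces? If $\J$ has a common zero in $\bB_d$, then $M_\J^*$ has an eigenvector. If $\J$ is not prime, then a zero divisor modulo $\J$ provides a non-trivial kernel. The remaining case is the one that the square root excludes when $d=1$. That argument is not available for $d\geq 2$, since there is no apparent reason for an ideal without common zeros to contain a zero-free function.

To our knowledge the question has been open for every $d\geq 2$. The known theorems asserting that maximal invariant subspaces have codimension one concern a single operator \cite{hedenmalm},\cite{atzmon},\cite{GHH}; see also \cite{BG} for shifts of finite multiplicity. The same goes for the recent theorem on trace class perturbations of subnormal operators \cite{GJWZ}. For commuting tuples, the standard results require subnormality \cite{yan},\cite{didas} or a spectrum that is rich inside the ball \cite{eschmeier}, and $M_\J$ need have neither. Moreover, a negative solution of the invariant subspace problem on Hilbert space has recently been announced (see \cite{CCFH} and the references there). If $B$ is a strict contraction without non-trivial invariant subspaces, then so is the pair $(B,0)$, which is pure, cyclic and has a non-zero annihilator. An answer must therefore make use of the smallness of the defect. Our main result shows that this is all that is needed (Theorems \ref{T:hyper} and \ref{T:inv}).

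\begin{theorem}\label{T:mainA}
Let $T=(T_1,\ldots,T_d)$ be a commuting row contraction on a Hilbert space of dimension at least two. Assume that $I-\sum_{k=1}^dT_kT_k^*$ is of trace class.
\begin{enumerate}
\item[\rm(1)] The $d$-tuple $T$ has a non-trivial invariant subspace.
\item[\rm(2)] If $T$ is pure and some $T_k$ is not a multiple of the identity, then $T$ has a non-trivial hyperinvariant subspace.
\end{enumerate}
\end{theorem}

This covers all $d$-contractions of finite rank in the sense of Arveson \cite{arveson2000}. For $\lambda\in\bB_d$, let $\fm_\lambda$ be the ideal of multipliers vanishing at $\lambda$. The case of rank one is a Gelfand--Mazur theorem for the weak-$*$ topology (Corollary \ref{C:maximal}).

\begin{theorem}\label{T:mainB}
The maximal elements among the proper weak-$*$ closed ideals of $\M_d$ are the ideals $\fm_\lambda$ with $\lambda\in\bB_d$. Equivalently, every maximal invariant subspace of $H^2_d$ has codimension one.
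\end{theorem}

The proof of Theorem \ref{T:mainA} is by contradiction, and it is organized as follows. Section \ref{S:prelim} collects background material. For a pure counterexample $T$, Lomonosov's inequality \cite{lomonosov} yields a state on the Calkin algebra that is weak-$*$ continuous on multipliers; compare \cite{simonic} for an earlier use of Lomonosov's method. In Section \ref{S:measures} we extract from such a state a Carleson measure on the sphere, with respect to which the real part of the reproducing kernel acts as a multiplication operator plus a compact one. Here we draw on the potential theory of Chalmoukis and Hartz \cite{CH}.

Section \ref{S:noncyclic} is the core of the paper. We show that such a measure always gives rise to non-cyclic multipliers that do not vanish identically on it (Theorem \ref{T:noncyclic}). They are produced by an iteration in the spirit of Scott Brown's \cite{brown}, in which the error is measured in total variation. There are two mechanisms for reducing the error, according to whether the multiplication operator is zero or not. They imitate, respectively, boundary zero sets of positive capacity and singular inner functions.

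In Section \ref{S:transform} we use determinants to construct an intertwiner from $T$ to its model $M_\J$, in the direction opposite to the one found in \cite{CT}. This step is unnecessary for Theorem \ref{T:mainB}. The pieces are assembled in Section \ref{S:existence}.

Section \ref{S:rigidity} gives applications to ideals and to rigidity. Call a proper weak-$*$ closed ideal $\J$ \emph{rigid} if no restriction of $M_\J$ to a proper invariant subspace has annihilator $\J$. For $d=1$ all non-zero ideals are rigid \cite[Theorem III.2.13]{bercovici}. Clou\^atre and Timko proved rigidity when $M_\J$ is nilpotent and gave a non-rigid ideal with a one-dimensional zero set. They left open whether rigidity can fail when the zero set has dimension zero \cite[Section 4]{CT}. We obtain the following (Corollary \ref{C:prime} and Example \ref{E:point}).

\begin{theorem}\label{T:mainC}
A weak-$*$ closed prime ideal of $\M_d$ is rigid if and only if it equals $\fm_\lambda$ for some $\lambda\in\bB_d$. Moreover, $\M_2$ has a non-rigid ideal whose zero set is a single point.
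\end{theorem}

\section{Preliminaries}\label{S:prelim}

Throughout, $d$ is a positive integer, Hilbert spaces are complex and invariant subspaces are closed. A subspace is \emph{hyperinvariant} for $T=(T_1,\ldots,T_d)$ if it is invariant for every operator that commutes with all the $T_k$. We write $\bS$ for the unit sphere of $\bC^d$.

\subsection{The Drury--Arveson space and its multipliers}\label{SS:DA}

The space $H^2_d$ is the Hilbert space of holomorphic functions on $\bB_d$ with reproducing kernel $k(z,w)=(1-\langle z,w\rangle)^{-1}$. Its norm is denoted by $\|\cdot\|$, and the coordinate functions by $x_1,\ldots,x_d$. We identify $\phi\in\M_d$ with the multiplication operator $M_\phi$, and call $\phi$ \emph{contractive} if $\|M_\phi\|\leq1$. The same terminology applies to operator-valued multipliers. The norm closure of the polynomials in $\M_d$ is denoted by $\A_d$.

For $0<r<1$ put $f_r(z)=f(rz)$. If $f$ is holomorphic on $\bB_d$, then $f_r\in\A_d$, and $\|f_r\|$ increases with $r$. This quantity is bounded exactly when $f\in H^2_d$, and then $f_r\to f$ in norm. For $\phi\in\M_d$ we have $\|M_{\phi_r}\|\leq\|M_\phi\|$. On bounded subsets of $\M_d$, weak-$*$ convergence is pointwise convergence on $\bB_d$. Testing on kernel functions, we see that
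\begin{equation}\label{Eq:strong}
M_{\phi_n}^*\to0\text{ strongly whenever the sequence }(\phi_n)\text{ is weak-$*$ null.}
\end{equation}
If $c\in\M_d$ is contractive, then
\begin{equation}\label{Eq:nearone}
\|1-c\|^2\leq2-2\re c(0).
\end{equation}
Hence contractive multipliers $c_n$ with $c_n(0)\to1$ converge weak-$*$ to $1$.

Let $[\J]$ denote the closure in $H^2_d$ of an ideal $\J\subset\M_d$. The next result is \cite[Theorem 2.4]{DRS}.

\begin{theorem}\label{T:DRS}
The map $\J\mapsto[\J]$ is an order isomorphism from the weak-$*$ closed ideals of $\M_d$ onto the invariant subspaces of $(M_{x_1},\ldots,M_{x_d})$. Its inverse is $\fN\mapsto\fN\cap\M_d$.
\end{theorem}

We also need three factorization results. They are \cite[Theorem 1.1]{AHMR}, \cite[Theorem 1.1]{JM} and the main theorem of \cite{hartz}, in this order.

\begin{theorem}\label{T:fact}
Let $\fE$ be a separable Hilbert space and let $F\in H^2_d\otimes\fE$.
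\begin{enumerate}
\item[\rm(1)] There are a contractive $b\in\M_d$ with $b(0)=0$ and a contractive multiplier $\Phi$ from $H^2_d$ to $H^2_d\otimes\fE$ such that $(1-b)F=\|F\|\Phi$.
\item[\rm(2)] There are $f\in H^2_d$ with $\|f\|\leq\|F\|$ and a contractive multiplier $\Psi$ from $H^2_d$ to $H^2_d\otimes\fE$ such that $F=f\Psi$.
\item[\rm(3)] A sequence in $\M_d$ that forms a contractive column multiplier also forms a contractive row multiplier.
\end{enumerate}
\end{theorem}

If $b$ is as in (1) and $s>0$, then von Neumann's inequality shows that
\begin{equation}\label{Eq:cutoff}
c=\frac{1-b}{1+s-b}
\end{equation}
is contractive, and $c(0)=1/(1+s)$. Letting $s\to0$, we find that $1-b$ belongs to no proper weak-$*$ closed ideal.

\begin{lemma}\label{L:HS}
Let $\fE$ have orthonormal basis $(e_j)$, and let $F:\bB_d\to B(\fE)$ satisfy $\sum_j\|Fe_j\|^2_{H^2_d\otimes\fE}<\infty$. Then $(1-b)F$ is a multiplier for some contractive $b\in\M_d$ with $b(0)=0$.
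\end{lemma}
\begin{proof}
Write $Fe_j=f_j\Psi_j$ as in Theorem \ref{T:fact}(2). Parts (1) and (3), applied to $(f_j)\in H^2_d\otimes\ell^2$, give $b$ such that the functions $m_j=(1-b)f_j$ form a bounded row multiplier. For a finitely supported sequence $(u_j)$ in $H^2_d$ we have
\[
(1-b)F\sum_ju_j\otimes e_j=\sum_jm_j\,(u_j\Psi_j).
\]
The norm of the right side is at most the norm of the row times $(\sum_j\|u_j\|^2)^{1/2}$.
\end{proof}

\subsection{Row contractions and functional calculus}\label{SS:row}

Let $T=(T_1,\ldots,T_d)$ be a commuting row contraction on $\fH$, so that the $T_k$ commute and $\sum_kT_kT_k^*\leq I$. Put
\[
\Delta=\Big(I-\sum_{k=1}^dT_kT_k^*\Big)^{1/2},\qquad\fE=\ol{\ran\Delta},\qquad T_\infty=\lim_{n\to\infty}\sum_{|w|=n}T_wT_w^*.
\]
Here $T_w=T_{i_1}\cdots T_{i_n}$ for a word $w=i_1\ldots i_n$, and the limit is a decreasing strong limit. We say that $T$ is \emph{pure} if $T_\infty=0$, and that $T$ has \emph{trace class defect} if $\Delta^2$ is of trace class. The following is contained in \cite{arveson1998},\cite{arveson2000},\cite{BES}. The function $\Theta$ is the characteristic function of $T$.

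\begin{theorem}\label{T:model}
There are a contraction $K:\fH\to H^2_d\otimes\fE$, a Hilbert space $\fF$ and a contractive multiplier $\Theta:\bB_d\to B(\fF,\fE)$ such that
\[
K^*(p\otimes e)=p(T)\Delta e,\qquad K^*K=I-T_\infty,\qquad KK^*+M_\Theta M_\Theta^*=I
\]
for all polynomials $p$ and all $e\in\fE$.
\end{theorem}

Compressing the last identity to the constant functions gives
\begin{equation}\label{Eq:theta0}
I-\Theta(0)\Theta(0)^*=\Delta^2|_\fE.
\end{equation}

Suppose that $K^*$ has dense range, as it does when $T$ is pure. For $\phi\in\M_d$, the operators $\phi_r(T)$ have norm at most $\|M_\phi\|$ by Drury's inequality \cite[Theorem 8.1]{arveson1998}. Hence they converge weakly, as $r\to1$, to the unique operator $\phi(T)$ such that
\[
\phi(T)K^*=K^*(M_\phi\otimes I).
\]
The map $\phi\mapsto\phi(T)$ is a unital homomorphism, and its kernel $\Ann(T)$ is a weak-$*$ closed ideal. The kernel of $\phi(T)$ and the closure of its range are hyperinvariant for $T$.

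Given a weak-$*$ closed ideal $\J$, we put $H_\J=H^2_d\ominus[\J]$ and let $M_\J$ be the compression of $(M_{x_1},\ldots,M_{x_d})$ to $H_\J$. This is a pure commuting row contraction with $\dim\fE\leq1$. Moreover $\phi(M_\J)^*=M_\phi^*|_{H_\J}$ and $\Ann(M_\J)=\J$.

Finally, we record Lomonosov's inequality \cite{lomonosov}. The essential norm is denoted by $\|\cdot\|_e$.

\begin{theorem}\label{T:lomonosov}
Let $\mathcal B\neq B(\fH)$ be a weakly closed subalgebra of $B(\fH)$. Then there are non-zero vectors $\xi,\eta\in\fH$ such that
\[
|\langle B\xi,\eta\rangle|\leq\|B\|_e\,|\langle\xi,\eta\rangle|,\qquad B\in\mathcal B.
\]
\end{theorem}

\subsection{Cauchy transforms}\label{SS:cauchy}

For a finite Borel measure $\tau$ on $\bS$, let
\[
C\tau(z)=\int k(z,\zeta)\,d\tau(\zeta),\qquad z\in\bB_d.
\]
If $\tau$ and $\tau'$ are real, then the reproducing property gives
\begin{equation}\label{Eq:energy}
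\re\langle(C\tau)_r,(C\tau')_r\rangle=\iint\re k(r\zeta,r\eta)\,d\tau(\zeta)\,d\tau'(\eta).
\end{equation}
The integrand is positive. Consequently, if $\tau$ is real and $|\tau|\leq\sigma$, then $\|C\tau\|\leq\|C\sigma\|$. For complex $\tau$ we obtain
\begin{equation}\label{Eq:domination}
\|C\tau\|\leq2\|C\sigma\|\quad\text{whenever }|\tau|\leq\sigma.
\end{equation}

\begin{lemma}\label{L:herglotz}
If $\tau$ is positive, then $\re C\tau\geq0$, and the functions $\exp(-C\tau)$ and $(1+C\tau)^{-1}$ are contractive multipliers.
\end{lemma}
\begin{proof}
For $\zeta\in\bS$, multiplication by $\langle\cdot,r\zeta\rangle$ is a strict contraction, so multiplication by $k(\cdot,r\zeta)$ has positive real part. The same is then true of multiplication by $(C\tau)_r$. Thus $\exp(-(C\tau)_r)$ and $(1+(C\tau)_r)^{-1}$ are contractive. Now let $r\to1$.
\end{proof}

\section{Measures on the sphere}\label{S:measures}

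Let $\mu$ be a finite positive measure on $\bS$. Suppose that restriction of polynomials to $\bS$ extends to a bounded operator $R:H^2_d\to L^2(\mu)$. We write $\wt f=Rf$. This is the limit of $f_r$ in $L^2(\mu)$, and $R^*g=C(g\mu)$. For $\phi\in\M_d$ the function $\wt\phi$ is bounded and $R(\phi f)=\wt\phi\wt f$, whence
\begin{equation}\label{Eq:intertwine}
M_\phi^*R^*g=R^*\big(\ol{\wt\phi}\,g\big),\qquad g\in L^2(\mu).
\end{equation}

We call such a measure $\mu$ \emph{tame} if it is non-zero, has no atoms, and satisfies
\begin{equation}\label{Eq:tame}
RR^*g+\ol{RR^*\ol g}=2\rho g+2Ag,\qquad g\in L^2(\mu).
\end{equation}
Here $A$ is a compact operator on $L^2(\mu)$ that is also bounded on $L^\infty(\mu)$, and $\rho\in L^\infty(\mu)$ is either zero or bounded below by a positive constant. For instance, if $d=1$ then normalized arclength is tame with $\rho=1/2$. The left side of \eqref{Eq:tame} is the operator with kernel $2\re k$, whose relevance to Carleson measures was observed in \cite{ARS}.

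\begin{lemma}\label{L:tame}
Let $\tau$ be a non-zero positive measure on $\bS$ with $C\tau\in H^2_d$. Then the restriction of $\tau$ to some Borel set is tame.
\end{lemma}
\begin{proof}
By \eqref{Eq:energy}, the positive symmetric measures
\[
d\pi_r(\zeta,\eta)=\re k(r\zeta,r\eta)\,d\tau(\zeta)\,d\tau(\eta)
\]
have mass at most $\|C\tau\|^2$. In particular, $\tau$ has no atoms. Let $\pi$ be a weak-$*$ cluster point of $\pi_r$ as $r\to1$. For real continuous functions $u,v$ we have
\begin{equation}\label{Eq:pi}
\re\langle C(u\tau),C(v\tau)\rangle=\int u(\zeta)v(\eta)\,d\pi(\zeta,\eta).
\end{equation}
Off the diagonal, the kernels converge locally uniformly to $P(\zeta,\eta)=\re k(\zeta,\eta)$, so $\pi$ agrees there with $P\,d\tau\,d\tau$. We set $P=0$ on the diagonal.

Let $Z\subset\bS$ be compact and $\tau$-null, and let $u_n$ be continuous functions decreasing to $1_Z$. The sequence $C(u_n\tau)$ is bounded in $H^2_d$ and tends to zero pointwise, hence weakly. Taking $u=u_n$ and $v=1$ in \eqref{Eq:pi} gives $\pi(Z\times\bS)=0$. The part of $\pi$ on the diagonal therefore has a density $\rho\geq 0$ with respect to $\tau$, and
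\begin{equation}\label{Eq:form}
\|C(u\tau)\|^2=\int\rho u^2\,d\tau+\iint P(\zeta,\eta)u(\zeta)u(\eta)\,d\tau(\zeta)\,d\tau(\eta)
\end{equation}
for real continuous $u$. This extends to real bounded Borel functions $u$. Indeed, take uniformly bounded continuous $u_n$ tending to $u$ almost everywhere. Then \eqref{Eq:form} and dominated convergence show that $C(u_n\tau)$ is a Cauchy sequence, and its limit must be $C(u\tau)$.

Since $P$ is integrable, the functions
\[
U_n(\zeta)=\int_{|\zeta-\eta|<1/n}P(\zeta,\eta)\,d\tau(\eta)
\]
tend to zero almost everywhere. By Egorov's theorem, there is a set $E$ of positive measure on which $U_n\to0$ uniformly. Shrinking $E$, we may assume that $\rho$ is bounded on $E$, and that it is either zero or bounded away from zero there. Let $\mu=\tau|_E$, and let $A$ be the integral operator with kernel $P$ with respect to $\mu$.

The kernel $P$ is bounded where $|\zeta-\eta|\geq1/n$. By Schur's test, the rest of the kernel defines an operator of norm at most $\sup_EU_n$, both on $L^2(\mu)$ and on $L^\infty(\mu)$. Hence $A$ is compact on $L^2(\mu)$ and bounded on $L^\infty(\mu)$. By \eqref{Eq:form}, the map $g\mapsto C(g\mu)$ is bounded from $L^2(\mu)$ to $H^2_d$. Its adjoint $R$ acts on polynomials by restriction. Finally, the two sides of \eqref{Eq:tame} define self-adjoint operators that commute with complex conjugation. By \eqref{Eq:form} their quadratic forms agree on real functions, so the operators are equal.
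\end{proof}

We now produce tame measures from states. The second half of the next proof is a variant of the fact that Henkin measures are absolutely continuous with respect to measures of finite energy, which is due to Chalmoukis and Hartz \cite{CH}.

\begin{theorem}\label{T:state}
Let $\omega$ be a state on $B(H^2_d)$ that vanishes on the compact operators and is weak-$*$ continuous on $\M_d$. Put
\[
\J_\omega=\{\phi\in\M_d:\omega(M_\phi M_\phi^*)=0\},
\]
and let $\psi\in\M_d\setminus\J_\omega$. Then there is a tame measure for which $\wt\psi\neq0$, while $\wt\phi=0$ for every $\phi\in\J_\omega$.
\end{theorem}
\begin{proof}
The formula $|\phi|_\omega=\omega(M_\phi M_\phi^*)^{1/2}$ defines a seminorm on $\M_d$, and $|\phi\phi'|_\omega\leq\|M_{\phi'}\|\,|\phi|_\omega$. The $\mathrm C^*$-algebra generated by $\A_d$ is an extension of $\mathrm C(\bS)$ by the compact operators \cite[Theorem 5.7]{arveson1998}. Hence there is a probability measure $\nu$ on $\bS$ such that
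\[
\omega(M_\phi)=\int\phi\,d\nu\quad\text{and}\quad|\phi|_\omega=\|\phi\|_{L^2(\nu)},\qquad\phi\in\A_d.
\]

We claim that $|\phi_n|_\omega\to0$ whenever $(\phi_n)$ is bounded in $\M_d$ and $t_n=\|\phi_n\|$ tends to $0$. We may assume that $t_n>0$. Apply Theorem \ref{T:fact}(1) to $\phi_n$, and define $c_n$ by \eqref{Eq:cutoff} with $s=\sqrt{t_n}$. Then $c_n\phi_n$ has multiplier norm at most $\sqrt{t_n}$, and $c_n\to1$ weak-$*$. Therefore
\[
|1-c_n|_\omega^2\leq2-2\re\omega(M_{c_n})\to0.
\]
The claim follows, since $|\phi_n|_\omega\leq\sqrt{t_n}+\|M_{\phi_n}\|\,|1-c_n|_\omega$.

Let $\phi\in\M_d$. By the claim, $|\phi-\phi_r|_\omega\to0$. Thus $\phi_r$ converges in $L^2(\nu)$ to a function $\phi^\flat$ of norm $|\phi|_\omega$. In particular, $E=\{\psi^\flat\neq0\}$ has positive measure. It now suffices to find a tame measure $\mu\leq\nu|_E$, for then $\wt\phi=\phi^\flat$ holds $\mu$-almost everywhere for each $\phi\in\M_d$.

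Put $t=\nu(E)/2$ and consider the weak-$*$ compact convex set
\[
\mathcal C=\Big\{h\in L^\infty(\nu):0\leq h\leq1_E,\ \int h\,d\nu=t\Big\}.
\]
Let $e(r)>0$ be the minimum of $\|(C(h\nu))_r\|^2$ over $\mathcal C$, and let $h^{(r)}$ be a minimizer. Put $F=(C(h^{(r)}\nu))_{r^2}$. Minimality and \eqref{Eq:energy} give
\[
\int h\re F\,d\nu\geq e(r),\qquad h\in\mathcal C.
\]
Hence the subset of $E$ where $\re F<e(r)/t$ has measure less than $t$; otherwise a multiple of its indicator function would violate this inequality. By Lemma \ref{L:herglotz}, the function $c=(1+tF/e(r))^{-1}$ is a contractive element of $\A_d$. We have just seen that $|c|\leq1/2$ on a set of measure at least $t$, so that
\[
|\omega(M_c)|\leq1-t/2,\qquad\text{while}\qquad c(0)=(1+t^2/e(r))^{-1}.
\]
By \eqref{Eq:nearone} and the weak-$*$ continuity of $\omega$, the number $e=\sup_re(r)$ must be finite.

The sets $\{h\in\mathcal C:\|(C(h\nu))_r\|^2\leq e\}$ are non-empty, weak-$*$ compact and decreasing in $r$. If $h$ lies in all of them, then $C(h\nu)\in H^2_d$. Lemma \ref{L:tame}, applied to $h\nu$, completes the proof.
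\end{proof}

\section{Non-cyclic multipliers}\label{S:noncyclic}

In this section we fix a tame measure $\mu$, with $R,\rho$ and $A$ as in \eqref{Eq:tame}. For $f\in H^2_d$ and $g\in L^2(\mu)$, put
\[
\kappa(f,g)=\int|\wt fg|\,d\mu.
\]
This quantity controls how far $R^*g$ is from being orthogonal to the invariant subspace generated by $f$, since every polynomial $p$ satisfies
\begin{equation}\label{Eq:kappa}
|\langle pf,R^*g\rangle|\leq\kappa(f,g)\sup_\bS|p|.
\end{equation}
Given $\Gamma>0$, we say that a pair $(f',g')$ is a \emph{$\Gamma$-improvement} of $(f,g)$ if
\[
\kappa(f',g')\leq\tfrac34\kappa(f,g)\quad\text{and}\quad\|f'-f\|^2+\|R^*(g'-g)\|^2\leq\Gamma\kappa(f,g).
\]
No bound on $g'-g$ in $L^2(\mu)$ is required. We will show that improvements always exist, with $\Gamma$ depending only on $\mu$.

We begin with the case $\rho=0$. The first lemma compares the two dual descriptions of the capacity of a small set.

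\begin{lemma}\label{L:block}
Assume that $\rho=0$, and let $\delta,\eps>0$. If $E\subset\bS$ is a Borel set of positive measure whose diameter is small enough, in terms of $\mu,\delta$ and $\eps$ only, then there are a number $e>0$, a bounded probability density $h$ vanishing off $E$, and a function $\phi\in H^2_d$ such that
\[
\|R^*h\|^2\leq2e,\qquad\|\phi\|^2\leq\frac1{\delta^2e},\qquad\int|\wt\phi|^2\,d\mu\leq\frac\eps e.
\]
In addition, $|\wt\phi|\leq1$ almost everywhere, and $|1-\wt\phi|\leq\delta$ almost everywhere on $E$.
\end{lemma}
\begin{proof}
Consider the convex set of all vectors $R^*h$, where $h$ is a bounded probability density vanishing off $E$. Let $F$ be the element of least norm in its closure, and put $e=\|F\|^2$. By weak-$*$ compactness, $F$ is the Cauchy transform of a probability measure, so $e\geq|F(0)|^2=1$. In particular, some $h$ satisfies $\|R^*h\|^2\leq2e$. Minimality gives $\re\langle F,R^*h\rangle\geq e$ for all $h$ as above, whence $\re\wt F\geq e$ almost everywhere on $E$.

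Put $\phi=F/(\delta e+F)$. Lemma \ref{L:herglotz} gives $\|\phi\|\leq\|F\|/(\delta e)$. Moreover $\wt\phi=\wt F/(\delta e+\wt F)$ and $\re\wt F\geq0$, which yields the two pointwise estimates.

It remains to show that $e\int|\wt\phi|^2d\mu\to0$ along any sequence of sets $E$ with diameters tending to zero. By \eqref{Eq:energy} we have
\[
e\geq\inf_{\zeta,\eta\in E}\re k(r\zeta,r\eta),\qquad0<r<1,
\]
so $e\to\infty$ along such a sequence. The functions $\sqrt e\,\phi$ are bounded in $H^2_d$ and satisfy
\[
|\sqrt e\,\phi(z)|\leq\frac1{\delta\sqrt e\,(1-|z|)},\qquad z\in\bB_d.
\]
Hence they tend to zero weakly. Both terms on the left side of \eqref{Eq:tame} define positive operators, so $RR^*\leq2A$ and $R$ is compact. The assertion follows.
\end{proof}

We now concentrate $g$ on a sparse random family of small sets, on which $f$ can be made small at a moderate cost. The balance between the two costs is the one familiar from the homogenization of perforated domains \cite{CM}.

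\begin{lemma}\label{L:improve0}
Assume that $\rho=0$. There is an absolute constant $\Gamma$ such that every pair $(f,g)\in H^2_d\times L^2(\mu)$ has a $\Gamma$-improvement.
\end{lemma}
\begin{proof}
We may assume that $\kappa=\kappa(f,g)>0$. Put $\delta=1/32$, and choose $\eps>0$ so that $\sqrt{2\eps\kappa}\,\|g\|_{L^2(\mu)}\leq\delta\kappa$. By a \emph{block} we mean a function $wh$, where $w>0$ and $h$ is obtained from Lemma \ref{L:block} for a set $E$ on which $|\wt f-a|\leq\delta|a|$ for some constant $a\neq0$.

Every non-zero function $u\geq0$ in $L^2(\mu)$ that vanishes where $\wt f=0$ dominates a block: choose a suitable set $E$ on which $u$ is bounded below, and take $w$ small. Start with $u=|g|1_{\{\wt f\neq0\}}$ and subtract blocks successively, keeping the remainder non-negative. At each step, choose a block whose integral is at least half the supremum of those available. These integrals tend to zero, so the limiting remainder dominates no block and must vanish.

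Stopping after finitely many steps, we obtain blocks $w_jh_j$ for $1\leq j\leq n$, with associated data $E_j,a_j,e_j,\phi_j$, and a decomposition $g=g_0+g_1+\cdots+g_n$ such that
\[
|g|=\sum_{j=0}^n|g_j|,\qquad|g_j|=w_jh_j\quad(1\leq j\leq n),\qquad\kappa(f,g_0)\leq\delta\kappa.
\]
Since $|\wt f|\geq|a_j|/2$ on $E_j$, we have $\sum_jw_j|a_j|\leq2\kappa$. Put
\[
s_j=w_je_j/|a_j|.
\]
After splitting each block into sufficiently many equal parts, we may assume that $s_j\leq\delta$ for every $j$.

Let $\beta_1,\ldots,\beta_n$ be independent random variables, where $\beta_j$ equals $1$ with probability $s_j$ and equals $0$ otherwise. Define
\[
f'=f-\sum_{j=1}^n(\beta_j-s_j)a_j\phi_j,\qquad g'=g_0+\sum_{j=1}^n\frac{\beta_j}{s_j}\,g_j.
\]
By independence, Lemma \ref{L:block} and \eqref{Eq:domination}, we have
\begin{align*}
\mathbb E\|f'-f\|^2&\leq\sum_{j=1}^n\frac{s_j|a_j|^2}{\delta^2e_j}=\frac1{\delta^2}\sum_{j=1}^nw_j|a_j|\leq\frac{2\kappa}{\delta^2},\\
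\mathbb E\|R^*(g'-g)\|^2&\leq\sum_{j=1}^n\frac{8w_j^2e_j}{s_j}=8\sum_{j=1}^nw_j|a_j|\leq16\kappa.
\end{align*}
Similarly, the function $\sigma=(\sum_js_j|a_j|^2|\wt{\phi_j}|^2)^{1/2}$ satisfies $\int\sigma^2d\mu\leq2\eps\kappa$.

Almost everywhere on $\bS$ we have $\mathbb E|Rf'|\leq|\wt f|+\sigma$. Almost everywhere on $E_j$ we have
\[
\mathbb E\big(|Rf'|\ \big|\ \beta_j=1\big)\leq\big|\wt f-(1-s_j)a_j\wt{\phi_j}\big|+\sigma\leq3\delta|a_j|+\sigma.
\]
Integrating these estimates against $|g_0|$ and $|g_j|$ respectively, we find
\[
\mathbb E\,\kappa(f',g')\leq\kappa(f,g_0)+3\delta\sum_{j=1}^nw_j|a_j|+\int\sigma|g|\,d\mu\leq8\delta\kappa=\kappa/4.
\]
Put $\Gamma=3(2\delta^{-2}+16)$. By Markov's inequality, each of the two conditions defining a $\Gamma$-improvement fails with probability at most $1/3$. Hence some outcome satisfies both.
\end{proof}

When $\rho>0$ the operator $R$ is not compact, and the random terms above can no longer be kept from interfering with one another. Instead, we multiply $\wt f$ by a rapidly oscillating analytic function and $\ol g$ by its reciprocal. This leaves $\kappa$ unchanged and barely moves $R^*g$. However, it makes $g$ small on half of the space, where $g$ can then be discarded. The model for this step is Esterle's use of slowly concentrating singular inner functions for weighted shifts \cite{esterle}. An interplay between singular inner factors and sets of positive capacity is also at work in the recent counterexample to the Brown--Shields conjecture \cite{CFG}.

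\begin{lemma}\label{L:improve1}
Assume that $\rho\geq\rho_0$ for some constant $\rho_0>0$. There is a constant $\Gamma$, depending only on $\mu$, such that every pair $(f,g)\in H^2_d\times L^2(\mu)$ has a $\Gamma$-improvement.
\end{lemma}
\begin{proof}
Again we assume that $\kappa=\kappa(f,g)>0$. Choose $N$ so large that the set $\Omega=\{|\wt f|\geq1/N,\ |g|\leq N\}$ satisfies $\int_\Omega|\wt fg|\,d\mu\geq2\kappa/3$. Define a bounded function $L\geq0$ by
\[
e^{2L}=1+|g|/|\wt f|\quad\text{on }\Omega,\qquad L=0\quad\text{off }\Omega.
\]
Since $\mu$ has no atoms, there are Borel functions $\eps_n:\bS\to\{-1,1\}$ tending to zero weak-$*$ in $L^\infty(\mu)$. Put
\[
b=\exp\big(-R^*(L/\rho)\big),\qquad b_n^\pm=\exp\big(-R^*((1\pm\eps_n)L/\rho)\big).
\]
These are contractive multipliers by Lemma \ref{L:herglotz}. Also $b_n^+b_n^-=b^2$, and $b_n^\pm\to b$ pointwise on $\bB_d$, hence weak-$*$.

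For real $u$, equation \eqref{Eq:tame} reads $\re RR^*u=\rho u+Au$. Thus $|\wt b|=\exp(-L-A(L/\rho))$ is bounded away from zero. The functions $p_n^\pm=Rb_n^\pm/\wt b$ are therefore uniformly bounded and tend to $1$ weak-$*$. They satisfy $p_n^+p_n^-=1$ and
\[
|p_n^\pm|=\exp\big(\mp\eps_nL\mp A(\eps_nL/\rho)\big).
\]
Because $A$ is compact, we infer that
\begin{equation}\label{Eq:modulus}
|p_n^\pm|-e^{\mp\eps_nL}\to0\quad\text{boundedly in measure}.
\end{equation}
Furthermore, \eqref{Eq:intertwine} and \eqref{Eq:strong} show that for each $w\in L^2(\mu)$,
\begin{equation}\label{Eq:gauge}
R^*\big(\ol{(p_n^\pm-1)}\,w\big)=M^*_{b_n^\pm-b}\,R^*\Big(w\big/\,\ol{\wt b}\Big)\to0\quad\text{in norm}.
\end{equation}

Let $\Omega_n=\Omega\cap\{\eps_n=-1\}$ and define
\[
v_n=\frac{(p_n^+-1)\wt f}{2\rho},\qquad f_n=f+R^*v_n,\qquad g_n=\ol{p_n^-}\,g\,1_{\bS\setminus\Omega_n}.
\]
The sequence $(v_n)$ is weakly null in $L^2(\mu)$, so $Av_n\to0$. Also $R^*\ol{v_n}\to0$ by \eqref{Eq:gauge}. Hence \eqref{Eq:tame} gives $RR^*v_n-2\rho v_n\to0$, which means that $Rf_n-p_n^+\wt f\to0$ in $L^2(\mu)$. As $(g_n)$ is bounded in $L^2(\mu)$ and $p_n^+p_n^-=1$, we obtain
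\[
\lim_{n\to\infty}\kappa(f_n,g_n)=\lim_{n\to\infty}\int_{\bS\setminus\Omega_n}|\wt fg|\,d\mu=\kappa-\frac12\int_\Omega|\wt fg|\,d\mu\leq\frac23\kappa.
\]
Next, write $|p_n^+-1|^2=|p_n^+|^2-1-2\re(p_n^+-1)$. The last term is weak-$*$ null, so \eqref{Eq:modulus} yields
\[
\limsup_{n\to\infty}\|f_n-f\|^2\leq\frac{\|R\|^2}{4\rho_0^2}\int|\wt f|^2(e^{2L}-1)\,d\mu\leq\frac{\|R\|^2}{4\rho_0^2}\,\kappa.
\]
Finally, $g_n-g=\ol{(p_n^--1)}\,g-\ol{p_n^-}\,g\,1_{\Omega_n}$. By \eqref{Eq:gauge} and \eqref{Eq:modulus},
\[
\limsup_{n\to\infty}\|R^*(g_n-g)\|^2\leq\|R\|^2\int_\Omega|g|^2e^{-2L}\,d\mu\leq\|R\|^2\kappa.
\]
Thus $(f_n,g_n)$ is a $\Gamma$-improvement for large $n$, with $\Gamma=2\|R\|^2(1+\rho_0^{-2})$.
\end{proof}

Iterating the last two lemmas gives the main result of this section.

\begin{theorem}\label{T:noncyclic}
Let $\mu$ be a tame measure, let $g\in L^2(\mu)$ and let $\eps>0$. Then there are $y\in(\ker R)^\perp$ and $\phi\in\M_d$ such that
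\[
\|y-R^*g\|<\eps,\qquad\wt\phi\neq0,\qquad M_\phi^*y=0.
\]
\end{theorem}
\begin{proof}
We first note that there are functions $f_0\in H^2_d$ with $\|Rf_0\|=1$ for which $\kappa(f_0,g)$ is arbitrarily small. Fix $\zeta$ in the support of $\mu$, and let $q_m$ be the polynomial $(1+\langle\cdot,\zeta\rangle)^m$ divided by its norm in $L^2(\mu)$. If $U$ is a neighbourhood of $\zeta$, then $q_m\to0$ uniformly on $\bS\setminus U$. Hence $\limsup_m\kappa(q_m,g)\leq\|g1_U\|_{L^2(\mu)}$. Since $\mu$ has no atoms, $\kappa(q_m,g)\to0$.

Start from such a function $f_0$ and from $g_0=g$. Using Lemma \ref{L:improve0} or Lemma \ref{L:improve1}, let $(f_{n+1},g_{n+1})$ be a $\Gamma$-improvement of $(f_n,g_n)$ for each $n\geq0$. Then $\kappa(f_n,g_n)\leq(3/4)^n\kappa(f_0,g)$. It follows that $f_n$ and $R^*g_n$ converge in norm to vectors $f\in H^2_d$ and $y\in(\ker R)^\perp$, with
\[
\max\{\|f-f_0\|,\|y-R^*g\|\}\leq\sum_{n=0}^\infty\sqrt{\Gamma(3/4)^n\kappa(f_0,g)}\leq8\sqrt{\Gamma\kappa(f_0,g)}.
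\]
If $\kappa(f_0,g)$ is small enough, then $\|y-R^*g\|<\eps$ and $\|Rf-Rf_0\|<1$, so that $Rf\neq0$. By \eqref{Eq:kappa}, the vector $y$ is orthogonal to the invariant subspace $\fN$ generated by $f$. The multipliers in $\fN$ are dense in it by Theorem \ref{T:DRS}, so one of them, say $\phi$, satisfies $\wt\phi\neq0$. Since $\phi H^2_d\subset\fN$, we have $M_\phi^*y=0$.
\end{proof}

\section{Transforming row contractions into their models}\label{S:transform}

Theorem \ref{T:noncyclic} produces vectors in $H^2_d$. To transfer them to the space on which $T$ acts, we need an intertwiner from $T$ to a compression of the $d$-shift. As in one variable \cite{nagy},\cite{TU}, the trace class condition is exploited through determinants. An additional difficulty is that transposition of matrix-valued multipliers does not preserve their norms when $d\geq2$. This is the reason for the factor $1-b$ below.

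\begin{lemma}\label{L:det}
Let $\fE$ be a separable Hilbert space and let $G:\bB_d\to B(\fE)$ be a contractive multiplier. Assume that $I-G(0)$ is positive with trace $t<1$. Then there are contractive $b,\chi\in\M_d$ and a multiplier $N:\bB_d\to B(\fE)$ such that
\[
b(0)=0,\qquad\chi(0)\geq1-t,\qquad GN=(1-b)\chi I.
\]
\end{lemma}
\begin{proof}
Fix an orthonormal basis $(e_j)$ of $\fE$. For a matrix $F$ with entries in $H^2_d$, let $\|F\|_2^2$ be the sum of the squares of the norms of its entries. This norm is invariant under transposition, and it does not increase when $F$ is multiplied on the left by a contractive multiplier. As in \eqref{Eq:nearone}, we have
\[
\|I-G\|_2^2\leq\sum_j\big(2-2\langle G(0)e_j,e_j\rangle\big)=2t.
\]

Let $G_n$ be the upper left $n\times n$ corner of $G$. Let $\chi_n$ be its determinant and $W_n$ its matrix of cofactors. Every tensor power of $G_n$ is a product of ampliations of $G_n$, so all the exterior powers of $G_n$ are contractive multipliers. In particular, $\chi_n$ and $W_n$ are contractive. Since $I-G_n(0)$ is positive with trace at most $t$, we also have $\chi_n(0)\geq1-t$.

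Cramer's rule gives $W_nG_n^{\mathsf T}=\chi_nI$, where $\mathsf T$ denotes transposition. Hence $F_n=W_n^{\mathsf T}-\chi_nI$ satisfies
\[
G_n(\chi_nI+F_n)=\chi_nI,\qquad\|F_n\|_2=\|W_n(I-G_n^{\mathsf T})\|_2\leq\sqrt{2t}.
\]
Extend $F_n$ by zeros. Passing to a subsequence, we may assume that $\chi_n\to\chi$ weak-$*$ and that $F_n\to F$ weakly with respect to $\|\cdot\|_2$. (If $\fE$ is finite-dimensional, simply take $n=\dim\fE$.) For $z\in\bB_d$ and $i,j\leq n$ we have
\[
\big\langle(\chi_n(z)I+F_n(z))e_j,G(z)^*e_i\big\rangle=\chi_n(z)\langle e_j,e_i\rangle.
\]
In the limit we obtain $G(\chi I+F)=\chi I$. Choose $b$ for $F$ as in Lemma \ref{L:HS}, and put $N=(1-b)(\chi I+F)$.
\end{proof}

In the next statement we use the notation of Subsection \ref{SS:row}. Prime ideals are proper by definition.

\begin{theorem}\label{T:alternative}
Let $T$ be a commuting row contraction on $\fH$ with trace class defect. Assume that $K^*$ has dense range and that $\J=\Ann(T)$ is prime. Then at least one of the following statements holds.
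\begin{enumerate}
\item[\rm(a)] There is $\psi\in\M_d\setminus\J$ such that $\psi(T)\ran K^*\subset\ran T_\infty^{1/2}$.
\item[\rm(b)] There is a non-zero operator $Y:\fH\to H_\J$ such that $YT_\infty=0$ and $Y\phi(T)=\phi(M_\J)Y$ for every $\phi\in\M_d$.
\end{enumerate}
If $T$ is pure, then {\rm(b)} holds.
\end{theorem}
\begin{proof}
Put $G=\Theta\,\Theta(0)^*$. By \eqref{Eq:theta0}, the operator $I-G(0)$ is positive and of trace class. Write $\fE=\fE_0\oplus\fE_1$ with $n=\dim\fE_0<\infty$, and let $P_1$ be the projection onto $\fE_1$. We choose $\fE_0$ so large that the trace $t$ of $P_1(I-G(0))P_1$ satisfies $2t<\operatorname{dist}(1,[\J])^2$. Apply Lemma \ref{L:det} to $P_1G|_{\fE_1}$ to obtain $b,\chi$ and $N$. Then $\chi\notin\J$ by \eqref{Eq:nearone}, and $1-b\notin\J$ by the remark following \eqref{Eq:cutoff}. Hence $\gamma=(1-b)\chi\notin\J$.

Define multipliers
\[
\Xi=\Theta(0)^*NP_1\quad\text{and}\quad\Pi=\gamma I-\Theta\Xi.
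\]
Then $P_1\Pi=0$, and $\Pi e=\gamma e$ for $e\in\fE_0$. Identify $\fE_0$ with $\bC^n$. For $u\in\fF$, the function
\[
v_u=\Pi\Theta u=\Theta(\gamma u-\Xi\Theta u)
\]
is a column of $n$ elements of $\M_d$, and $H^2_dv_u\subset\ran M_\Theta$. Let $\mathbb K$ be the field of fractions of $\M_d/\J$.

Suppose first that the images of the columns $v_u$ span $\mathbb K^n$. Clearing denominators, we find $\psi_0\notin\J$ such that
\[
\psi_0(H^2_d\otimes\fE_0)\subset\ran M_\Theta+[\J]\otimes\fE.
\]
Since $\gamma I=\Pi+\Theta\Xi$, the multiplier $\psi=\psi_0\gamma\notin\J$ maps all of $H^2_d\otimes\fE$ into the space on the right. Now $K^*$ vanishes on $[\J]\otimes\fE$, so $\psi(T)\ran K^*\subset\ran K^*M_\Theta$. By Theorem \ref{T:model},
\[
K^*M_\Theta M_\Theta^*K=T_\infty-T_\infty^2\leq T_\infty.
\]
Douglas's range inclusion lemma gives $\ran K^*M_\Theta\subset\ran T_\infty^{1/2}$, and (a) follows.

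Suppose next that these images do not span $\mathbb K^n$. Then there is a row $a$ of $n$ multipliers, not all in $\J$, such that $av_u\in\J$ for every $u\in\fF$. Put
\[
Y_0=P_{H_\J}M_{a\Pi}:H^2_d\otimes\fE\to H_\J.
\]
Then $Y_0(M_\phi\otimes I)=\phi(M_\J)Y_0$ and $Y_0M_\Theta=0$. Also $Y_0\neq0$, because $a\Pi$ agrees with $\gamma a$ on $\fE_0$ and $\J$ is prime. Let $Y=Y_0K$. By Theorem \ref{T:model} we have $YK^*=Y_0$. Thus $Y\neq0$ and $YK^*K=Y$, that is, $YT_\infty=0$. The intertwining relation holds on the dense subspace $\ran K^*$, so (b) follows.

Finally, if $T$ is pure, then (a) would force $\psi(T)=0$, which is impossible.
\end{proof}

\section{Existence of invariant subspaces}\label{S:existence}

We can now prove Theorem \ref{T:mainA}, beginning with its second part.

\begin{theorem}\label{T:hyper}
Let $T$ be a pure commuting row contraction on $\fH$ with trace class defect. If some $T_k$ is not a multiple of the identity, then $T$ has a non-trivial hyperinvariant subspace.
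\end{theorem}
\begin{proof}
Suppose that there is none, and put $\J=\Ann(T)$. For every $\phi\notin\J$, the operator $\phi(T)$ is then injective with dense range. In particular, $\J$ is prime.

The commutant $\mathcal B$ of $T$ is a proper weakly closed subalgebra of $B(\fH)$. Let $\xi,\eta$ be given by Theorem \ref{T:lomonosov}. Since $\mathcal B\xi$ is dense, we have $\langle\xi,\eta\rangle\neq0$, and we may assume that $\langle\xi,\eta\rangle=1$. The functional $B\mapsto\langle B\xi,\eta\rangle$ is then unital and contractive on the image of $\mathcal B$ in the Calkin algebra. By the Hahn--Banach theorem, it extends to a state $\omega_0$ on $B(\fH)$ that vanishes on the compact operators. As $K$ is an isometry, the formula
\[
\omega(X)=\omega_0\big(K^*(X\otimes I)K\big),\qquad X\in B(H^2_d),
\]
defines a state. It is weak-$*$ continuous on $\M_d$, because
\[
\omega(M_\phi)=\omega_0(\phi(T))=\langle(M_\phi\otimes I)K\xi,K\eta\rangle.
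\]
If $X=\langle\cdot,q\rangle p$ for polynomials $p$ and $q$, then $K^*(X\otimes I)K=p(T)\Delta^2q(T)^*$ is compact. Hence $\omega$ vanishes on the compact operators.

We claim that $\J_\omega=\J$. The identity $\omega(M_\phi M_\phi^*)=\omega_0(\phi(T)\phi(T)^*)$ shows that $\J\subset\J_\omega$. Conversely, if $\phi\in\J_\omega$, then the Cauchy--Schwarz inequality gives
\[
\langle\phi(T)B\xi,\eta\rangle=\omega_0(\phi(T)B)=0,\qquad B\in\mathcal B.
\]
Thus $\phi(T)$ does not have dense range, and $\phi\in\J$.

Let $Y:\fH\to H_\J$ be given by Theorem \ref{T:alternative}. The subspace $\ol{\ran Y}\oplus[\J]$ of $H^2_d$ is invariant and strictly contains $[\J]$. By Theorem \ref{T:DRS}, it contains a multiplier $\psi\notin\J$. Theorem \ref{T:state} provides a tame measure $\mu$ such that $[\J]\subset\ker R$ and $R\psi\neq0$. It follows that $(\ker R)^\perp\subset H_\J$ and that $RY\neq0$.

Choose $g\in L^2(\mu)$ with $Y^*R^*g\neq0$. Applying Theorem \ref{T:noncyclic} with $\eps$ small enough, we obtain $y\in H_\J$ and $\phi\in\M_d$ such that
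\[
Y^*y\neq0,\qquad R\phi\neq0,\qquad M_\phi^*y=0.
\]
In particular $\phi\notin\J$, so $\phi(T)$ has dense range. On the other hand,
\[
\phi(T)^*Y^*y=Y^*\phi(M_\J)^*y=Y^*M_\phi^*y=0.
\]
This is a contradiction.
\end{proof}

If $T$ is not pure, we compare $T^*$ with a \emph{spherical isometry}, that is, a commuting $d$-tuple $V$ with $\sum_kV_k^*V_k=I$. Such a tuple extends to a commuting tuple of normal operators \cite{athavale}. On a space of dimension at least two, it has a non-trivial invariant subspace \cite{yan},\cite{didas}.

\begin{theorem}\label{T:inv}
Let $T$ be a commuting row contraction with trace class defect on a Hilbert space $\fH$ of dimension at least two. Then $T$ has a non-trivial invariant subspace.
\end{theorem}
\begin{proof}
Suppose that there is none. By Theorem \ref{T:hyper}, $T$ is not pure. The identity $\sum_kT_kT_\infty T_k^*=T_\infty$ shows that $\ker T_\infty$ is invariant for $T^*$. Hence $Q=T_\infty^{1/2}$ is injective and has dense range. The same identity shows that the equations
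\[
V_kQ=QT_k^*,\qquad1\leq k\leq d,
\]
define a spherical isometry $V$ on $\fH$. Let $\fL$ be a non-trivial invariant subspace for $V$. The closed subspace $Q^{-1}(\fL)$ is invariant for $T^*$, and it is proper because $Q$ has dense range. We reach a contradiction by showing that it is non-zero.

If $\Delta=0$, then $Q=I$ and we are done. Otherwise, the closure of $\ran K^*$ is a non-zero invariant subspace for $T$, so $K^*$ has dense range. As before, $\J=\Ann(T)$ is prime. Alternative (b) of Theorem \ref{T:alternative} is excluded because $T_\infty$ has dense range. Thus there is $\psi\notin\J$ with $\psi(T)\ran K^*\subset\ran Q$.

Let $U$ be a commuting normal extension of $V$, which we take to be minimal, so that $\sum_kU_k^*U_k=I$. The operators $\psi_r(U^*)^*$ form a bounded net in a commutative von Neumann algebra, and they leave $\fH$ and $\fL$ invariant. Let $D$ be the restriction to $\fH$ of a weak-$*$ cluster point as $r\to1$. Then $D$ is subnormal, $D\fL\subset\fL$ and $DQ=Q\psi(T)^*$. In particular, $\psi(T)\ran Q\subset\ran Q$.

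Since $K^*K+Q^2=I$, we have $\fH=\ran K^*+\ran Q$. Therefore $\ran\psi(T)\subset\ran Q$, and $\psi(T)=QZ$ for some bounded operator $Z$. From $QZQ=\psi(T)Q=QD^*$ we get $D^*=ZQ$. This operator is injective, because $\psi(T)$ and $Q$ are. Since $D$ is subnormal, $\ker D\subset\ker D^*$, so $D=QZ^*$ is injective as well. Hence $Z^*\fL$ is a non-zero subset of $Q^{-1}(\fL)$.
\end{proof}

In these two proofs, the trace class hypothesis enters only through Theorem \ref{T:alternative}; compactness of $\Delta$ suffices elsewhere. We do not know whether it can be relaxed.

\section{Maximal ideals and rigidity}\label{S:rigidity}

A \emph{maximal} invariant subspace is one that is maximal among the proper invariant subspaces. The next result contains Theorem \ref{T:mainB}. Its last part provides a substitute for the roots $\theta^{1/n}$ of a singular inner function.

\begin{corollary}\label{C:maximal}
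The following statements hold.
\begin{enumerate}
\item[\rm(1)] If $T$ is a commuting row contraction with trace class defect, then every maximal invariant subspace for $T$ has codimension one. This applies in particular to the $d$-shift on $H^2_d\otimes\bC^n$.
\item[\rm(2)] The maximal proper weak-$*$ closed ideals of $\M_d$ are the ideals $\fm_\lambda$ with $\lambda\in\bB_d$.
\item[\rm(3)] If a proper weak-$*$ closed ideal $\J$ has no common zero in $\bB_d$, then there are proper weak-$*$ closed ideals $\J\subset\J_1\subset\J_2\subset\cdots$ whose union is weak-$*$ dense in $\M_d$.
\end{enumerate}
\end{corollary}
\begin{proof}
(1) Let $\fM$ be a maximal invariant subspace, and let $T'$ be the compression of $T$ to $\fM^\perp$. Then $I-\sum_kT'_kT_k'^*$ is the compression of $\Delta^2$, so $T'$ has trace class defect. Since $T'$ has no non-trivial invariant subspace, Theorem \ref{T:inv} gives $\dim\fM^\perp=1$.

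(2) Each $\fm_\lambda$ has codimension one. Conversely, let $\J$ be maximal. By (1) and Theorem \ref{T:DRS}, the space $H_\J$ is spanned by a joint eigenvector of the operators $M_{x_k}^*$. Such a vector is a multiple of $k(\cdot,\lambda)$ for some $\lambda\in\bB_d$, so $\J=\fm_\lambda$.

(3) Take a maximal chain of proper invariant subspaces containing $[\J]$. If the closure of its union were proper, it would be a maximal invariant subspace, and (2) would produce a common zero of $\J$. Hence the union is dense. By separability, the chain contains an increasing sequence with dense union. Now apply Theorem \ref{T:DRS}.
\end{proof}

We turn to rigidity, as defined in the introduction.

\begin{corollary}\label{C:prime}
A weak-$*$ closed prime ideal $\J\subset\M_d$ is rigid if and only if $\J=\fm_\lambda$ for some $\lambda\in\bB_d$.
\end{corollary}
\begin{proof}
If $\J=\fm_\lambda$, then $\dim H_\J=1$ and rigidity is clear. Otherwise, Corollary \ref{C:maximal} provides a proper weak-$*$ closed ideal $\mathcal I$ that strictly contains $\J$. The subspace $\fM=[\mathcal I]\ominus[\J]$ is proper in $H_\J$ and invariant for $M_\J$. Since $\J$ is prime,
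\[
\Ann(M_\J|_\fM)=\{\phi\in\M_d:\phi\,\mathcal I\subset\J\}=\J.\qedhere
\]
\end{proof}

We end with the example announced in Theorem \ref{T:mainC}. It is elementary and does not depend on Sections \ref{S:measures}--\ref{S:existence}. The idea is to place one singular inner function on each disc of a family passing through a common boundary point.

\begin{example}\label{E:point}
Let $\theta(z)=\exp(-(1+z)/(1-z))$. For $0\leq c\leq1$, define $\gamma_c:\bD\to\bB_2$ and a proper weak-$*$ closed ideal $\mathcal I_c\subset\M_2$ by
\[
\gamma_c(z)=\Big(\frac{1+z}2,\ c\,\frac{1-z}2\Big),\qquad\mathcal I_c=\{\phi\in\M_2:\phi\circ\gamma_c\in\theta H^\infty(\bD)\}.
\]
Put $w=(0,1/2)$ and
\[
\J=\fm_w\cap\bigcap_{0<c\leq1}\mathcal I_c.
\]
The multiplier $\theta\circ x_1$ has no zeros. It lies in every $\mathcal I_c$, since $\theta((1+z)/2)=e^{-1}\theta(z)^2$. Thus $(\theta\circ x_1)\fm_w\subset\J$, and the zero set of $\J$ is $\{w\}$.

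Let $\fM$ be the closure of the range of $x_2(M_\J)$, an invariant subspace for $M_\J$. For $c>0$ the function $x_2\circ\gamma_c$ is outer, and $x_2(w)\neq0$. Hence $x_2\phi\in\J$ only if $\phi\in\J$, which says that
\[
\Ann(M_\J|_\fM)=\J.
\]
On the other hand, $\phi\circ\gamma_c\to\phi\circ\gamma_0$ boundedly and pointwise as $c\to0$, so $\J\subset\mathcal I_0$. Clearly $x_2\in\mathcal I_0$ as well. It follows that $\fM\oplus[\J]\subset[\mathcal I_0]\neq H^2_2$, so $\fM\neq H_\J$. The cyclic pure commuting pair $M_\J$ therefore has a proper invariant subspace with the same annihilator, even though this annihilator vanishes at only one point.\qed
\end{example}

\end{document}
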